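\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,esint}
\usepackage[margin=2.6cm]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{theoremletter}{Theorem}
\renewcommand{\thetheoremletter}{\Alph{theoremletter}}
\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S}
\newcommand{\jy}{\langle y\rangle}
\newcommand{\eps}{\varepsilon}
\newcommand{\cF}{\mathcal F}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\cY}{\mathcal Y}
\newcommand{\sh}{\mathsf s}
\newcommand{\step}[1]{\medskip\noindent{\bf #1}}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\dive}{div}

\title[Isolated singularities of the $Q$-curvature equation]{The critical dimension for isolated singularities of the $Q$-curvature equation}
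\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider positive solutions to the constant $Q$-curvature equation on a punctured ball with an arbitrary smooth background metric. For $5\le n\le29$, we prove that a solution bounded away from zero either extends smoothly or is asymptotic to an Emden--Fowler solution. This applies to every solution defining a complete metric, with no sign condition on its Laplacian or scalar curvature. The range is sharp: for each $n\ge30$ we construct a smooth background and a complete solution with arbitrarily fast growth along a sequence. This settles the scalar case of a problem posed by J.~H.~Andrade and J.~M.~do~\'O.
\end{abstract}

\maketitle

\section{Description of the results}

Let $g$ be a smooth metric on the unit ball $B_1\subset\R^n$, $n\ge5$. This paper concerns the behavior at the origin of positive smooth solutions to the {\it constant $Q$-curvature equation}
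\begin{equation}\label{eq}
P_gu=u^p\quad\text{in}\quad B_1^*=B_1\setminus\{0\},\qquad p=\frac{n+4}{n-4}.
\end{equation}
With $\gamma=(n-4)/2$, the {\it Paneitz operator} and the {\it $Q$-curvature} are
\begin{align*}
P_gu&=\Delta_g^2u-\dive\Big[\Big(\tfrac{(n-2)^2+4}{2(n-1)(n-2)}R_g\,g-\tfrac4{n-2}\Ric_g\Big)du\Big]+\gamma Q_gu,\\
Q_g&=-\tfrac1{2(n-1)}\Delta_gR_g+\tfrac{n^2-4}{8n(n-1)^2}R_g^2-\tfrac2{(n-2)^2}|\Ric_g^\circ|^2,
\end{align*}
where $\Ric^\circ$ is the trace-free Ricci tensor. Equation \eqref{eq} says that $u^{2/\gamma}g$ has constant positive $Q$-curvature. We call $u$ {\it complete} if every curve tending to the origin has infinite length in this metric. The expected local models are the {\it Emden--Fowler} (or Delaunay) solutions $u_{a,T}$ of Theorem~\ref{thmA} below.

Andrade and do \'O \cite[Section 6]{AO} asked in which dimensions these models describe the singular solutions of \eqref{eq}, and of a system containing it, when $g$ is not flat. Our two theorems give the exact answer for \eqref{eq}.

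\begin{theorem}\label{main}
Assume that $5\le n\le29$, or that the Weyl tensor satisfies $|W_g(0)|+|\nabla W_g(0)|>0$. Let $u$ be a positive solution to \eqref{eq} such that
\begin{equation}\label{pos}
\liminf_{x\to0}u(x)>0,
\end{equation}
which is automatic if $u$ is complete. Then either $u$ extends smoothly to $B_1$, or there exist an Emden--Fowler solution $u_{a,T}$ and $\alpha>0$ such that, in normal coordinates at the origin,
\begin{equation}\label{asym}
u(x)=(1+O(|x|^\alpha))\,u_{a,T}(x)\quad\text{as}\quad x\to0.
\end{equation}
\end{theorem}

\begin{theorem}\label{counter}
Let $n\ge30$ and let $\varphi:(0,1)\to(0,\infty)$ be any function. There exist a smooth metric $g$ on $B_1$, Euclidean to infinite order at the origin, and a complete solution $u$ to \eqref{eq} with
\[
u(x)\ge C^{-1}|x|^{-\gamma}\qquad\text{and}\qquad\limsup_{x\to0}\frac{u(x)}{\varphi(|x|)}=\infty.
\]
\end{theorem}

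Since Theorem~\ref{main} is local, it has the following immediate consequence.

\begin{corollary}
Let $(M,g)$ be any closed manifold of dimension $5\le n\le29$ and let $\mathcal Z\subset M$ be finite. Every complete conformal metric of constant positive $Q$-curvature on $M\setminus\mathcal Z$ is asymptotic to a rescaled Delaunay metric on each end.
\end{corollary}

\begin{remark}
Condition \eqref{pos} is necessary for the conclusion, and it holds if $u$ is superharmonic. It cannot be omitted even for the flat metric: Huang, Li and Pu \cite{HLP} construct solutions with $\liminf u=0$ and $\limsup u=\infty$ for all $n\ge5$. See also \cite{WYY}.
\end{remark}

We now recall the earlier work. The blow-up limits were classified by Lin \cite{Lin} and by Frank and K\"onig \cite{FK}. Put
\[
c(n)=\tfrac{n(n-4)(n^2-4)}{16},\quad K_0=\gamma^2(\gamma+2)^2,\quad K_2=\gamma^2+(\gamma+2)^2,\quad a_0=K_0^{\gamma/4}.
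\]

\begin{theoremletter}\label{thmA}
A positive solution to $\Delta^2u=u^p$ in $\R^n\setminus\{0\}$ is either a bubble
\[
U_{\xi,\lambda}=\lambda^{-\gamma}U\Big(\frac{\cdot-\xi}\lambda\Big),\qquad U(y)=c(n)^{\gamma/4}\Big(\frac2{1+|y|^2}\Big)^\gamma,
\]
or $u_{a,T}(x)=|x|^{-\gamma}v_a(-\ln|x|+T)$ with $a\in(0,a_0]$ and $T\in\R$. Here $v_a$ is the periodic solution to
\begin{equation}\label{ode}
v^{(4)}-K_2v''+K_0v=v^p
\end{equation}
with $v_a(0)=\min v_a=a$. It is constant exactly when $a=a_0$.
\end{theoremletter}

For the flat metric and superharmonic $u$, Jin and Xiong \cite{JX} proved sharp two-sided bounds, and \eqref{asym} was obtained by Andrade and do \'O \cite{AO} and by Ratzkin \cite{Ra}. We know of no earlier result of this kind for \eqref{eq} on general backgrounds, in any dimension.

For the Yamabe equation, the flat case is due to Caffarelli, Gidas and Spruck \cite{CGS}; see also \cite{KMPS}. General metrics were treated by Marques \cite{Ma} for $n\le5$ and by Xiong and Zhang \cite{XZ} for $n=6$. The work closest to ours is the following recent theorem of Han, Jiang, Wang, Xiong and Zhang \cite{H1,H2}.

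\begin{theoremletter}
For $3\le n\le29$ and any smooth metric, an isolated singularity of a positive solution to the Yamabe equation is removable or asymptotic to a Fowler solution. This fails for each $n\ge30$.
\end{theoremletter}

The number $29$ arises as follows. By \eqref{pos}, a bubble of scale $\lambda$ interacts with the rest of the solution at order at least $\lambda^\gamma$. The Taylor term of degree $d$ of the metric acts on it at order $\lambda^{2d}$. So only degrees $d\le\gamma/2$ matter, and they enter through a quadratic form. We show that this form is definite up to dimension $29$ and indefinite from dimension $30$ on. Forms of this type come from compactness theory \cite{Br,BM,KMS,WZ,GKW1}. We compute ours from the second variation of the total $Q$-curvature on transverse traceless tensors, an approach also used in \cite{GKW2}.

The main analytic step is the next statement.

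\begin{proposition}\label{estimates}
Under the hypotheses of Theorem~\ref{main}, $u\le C|x|^{-\gamma}$ near the origin. If the Pohozaev invariant of $u$ vanishes, then the singularity is removable.
\end{proposition}

For the upper bound we test the equation against the dilation Jacobi field of a bubble and use the convexity of $u^p$. This idea appears in \cite{H1} for the Yamabe equation, where it is carried out with exterior Dirichlet problems and the Harnack inequality. Having no maximum principle, we work instead with a Riesz-type potential and a scale-invariant integral norm. The resulting inequality (Proposition~\ref{balance}) remains valid when the singular point lies inside the bubble, so it gives the removability statement too. Theorem~\ref{counter} uses polynomial perturbations of the metric, as in \cite{Br,BM,H2}. We insert all bubbles at once and solve the reduced equations by varying the metric, so no nondegenerate critical point of a reduced energy is needed.

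Section~\ref{s2} collects preliminary facts. Section~\ref{s3} studies the Jacobi fields and the quadratic form. Proposition~\ref{estimates} is proved in Section~\ref{s4}, Theorem~\ref{main} in Section~\ref{s5}, and Theorem~\ref{counter} in Section~\ref{s6}.

\section{Preliminaries}\label{s2}

We write $\jy=(1+|y|^2)^{1/2}$, and $A\asymp B$ if $C^{-1}B\le A\le CB$. The fundamental solution of $\Delta^2$ is $\Gamma$, a positive multiple of $|x|^{4-n}$. We fix a cut-off function $0\le\chi\le1$, equal to $1$ on $B_1$ and supported in $B_2$.

\subsection{Perturbations of the flat metric}
Throughout, $h$ denotes a field of trace-free symmetric matrices and $P_h$ the Paneitz operator of the metric $e^h$. It is symmetric with respect to Lebesgue measure. We write $P_{th}=\Delta^2+tP'_h+t^2P''_h+O(t^3)$ and set
\[
[h]_\kappa=\sup_y\sum_{j\le4}\jy^{j-\kappa}|\nabla^jh|,\qquad
\|\phi\|_{m,s}=\sup_y\sum_{j\le m}\jy^{s+j}\Big(\fint_{B_{\jy/2}(y)}|\nabla^j\phi|^{2n}\Big)^{\frac1{2n}}.
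\]
The coefficient of $\partial^\alpha$ in $P_h$ is a sum of smooth functions of $h$ times products of derivatives of $h$ of total order $4-|\alpha|$. Hence, if $[h]_0\le1$,
\begin{equation}\label{pert}
\begin{aligned}
\|(P_h-\Delta^2)\phi\|_{0,s+4-\kappa}&\le C[h]_\kappa\|\phi\|_{4,s},\\
\|(P_h-\Delta^2-P_h')\phi\|_{0,s+4-2\kappa}&\le C[h]^2_\kappa\|\phi\|_{4,s}.
\end{aligned}
\end{equation}

\begin{lemma}\label{green}
Let $h$ be smooth and supported in $B_2$, with $h(0)=0$ and $\|h\|_{C^5}\le\eta$. If $\eta=\eta(n)$ is small, then $P_h$ is coercive on $\dot H^2(\R^n)$. The kernel $G$ of its inverse satisfies $\frac12\le G(x,y)/\Gamma(x-y)\le2$, and this quotient tends to $1$ as $x,y\to0$.
\end{lemma}

\begin{proof}
Coercivity follows from the Sobolev inequality. The parametrix $G_0(x,y)=\Gamma(e^{\chi(x-y)h(y)/2}(x-y))$ satisfies $P_hG_0=\mathrm{Id}-R$, where
\[
|R(x,y)|\le C\eta K(x,y),\qquad K(x,y)=1_{B_4}(x)\big(|x-y|^{1-n}+|x-y|^{4-n}\big).
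\]
The compositions of kernels obey $K\circ K\le CK$ and $\Gamma\circ K\le C\min\{1,|x-y|^{1/2}\}\Gamma$. So $G=G_0\sum_{j\ge0}R^j$ converges and has the stated properties.
\end{proof}

\subsection{The linearized operator at a bubble}
Let $V=pU^{p-1}$ and $L=\Delta^2-V$. Let $Z_0,Z_1,\dots,Z_n$ be the derivatives of $U_{\xi,\lambda}$ in $\lambda,\xi_1,\dots,\xi_n$ at $(\xi,\lambda)=(0,1)$. Then
\begin{equation}\label{Z0}
Z_0=\gamma\,\frac{|y|^2-1}{|y|^2+1}\,U,\qquad\int VZ_0=\gamma\int U^p>0.
\end{equation}
Fix $\zeta_j\in C_c^\infty(B_1)$ with $\int\zeta_iZ_j=\delta_{ij}$, fix $q\in(1,\frac n{n-4})$, and put
\[
\|w\|_*=\sup_{R\ge1}\Big(\fint_{B_R}|w|^q\Big)^{1/q}.
\]

\begin{lemma}\label{linear}
{\rm(i)} Let $0<s<n-4$ and $\|f\|_{0,s+4}<\infty$. There is a unique $\phi=Sf$ with $\|\phi\|_{4,s}<\infty$ such that $L\phi=f-\sum_j(\int fZ_j)\zeta_j$ and $\int\zeta_j\phi=0$ for all $j$. Moreover, $\|Sf\|_{4,s}\le C\|f\|_{0,s+4}$.

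\noindent{\rm(ii)} There is $C=C(n)$ with the following property. Let $G$ be a kernel with $0\le G\le3\Gamma$ and $|G/\Gamma-1|\le1/C$ on $B_C\times B_C$. If $\|w\|_*<\infty$, $w=G(Vw+f)$ and $\int\zeta_jw=0$ for all $j$, then $\|w\|_*\le C\int U|f|$.
\end{lemma}

\begin{proof}
Suppose $w=\Gamma*(Vw)$ and $\int U^p|w|<\infty$. By stereographic projection, $w/U$ is an integrable solution to $P_{\Sp^n}\phi=p\,c(n)\phi$, hence a first spherical harmonic. So $w$ is in the span of the $Z_j$.

(i) Between the weighted spaces, $\Delta^2$ is an isomorphism and $V$ is compact. Thus $L$ has index zero, its kernel is spanned by the $Z_j$, and its range is their annihilator.

(ii) Since $\|\Gamma(\cdot-y)\|_*\le CU(y)$, we have $\|Gf\|_*\le C\int U|f|$. Also $\int_{|y|>R}UV|w|\le CR^{-4}\|w\|_*$. If (ii) fails, there are $G_k,w_k,f_k$ with $G_k/\Gamma\to1$ locally uniformly, $\|w_k\|_*=1$ and $\int U|f_k|\to0$. Convolution with $\Gamma$ is locally compact, so a subsequence of $w_k$ converges in $L^1_{\rm loc}$ to a solution of $w=\Gamma*(Vw)$ with $\|w\|_*\le1$. The orthogonality conditions give $w=0$. Then $\int UV|w_k|\to0$, and so $\|w_k\|_*\to0$, a contradiction.
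\end{proof}

\subsection{Cylindrical transformation and Pohozaev integral}
Put $t=-\ln|x|$, $\theta=x/|x|$ and $v(t,\theta)=|x|^\gamma u(x)$. Then $\Delta^2$ becomes
\[
\Delta^2_{\rm cyl}=\partial_t^4-K_2\partial_t^2+K_0+\Delta_\theta^2+2\partial_t^2\Delta_\theta-J_0\Delta_\theta,\qquad J_0=\tfrac{n(n-4)}2.
\]
On spherical harmonics of degree $l$ it equals $(\partial_t^2-(l+\gamma)^2)(\partial_t^2-(l+\gamma+2)^2)$. The {\it Pohozaev integral}
\begin{multline*}
\cP(t,v)=\int_{\Sp^{n-1}}\Big(-v_{ttt}v_t+\tfrac12v_{tt}^2+\tfrac{K_2}2v_t^2+|\nabla_\theta v_t|^2\\
-\tfrac12(\Delta_\theta v)^2-\tfrac{J_0}2|\nabla_\theta v|^2-\tfrac{K_0}2v^2+\tfrac{v^{p+1}}{p+1}\Big)d\theta
\end{multline*}
has $t$-derivative $-\int v_t(\Delta^2_{\rm cyl}v-v^p)\,d\theta$. It is constant for flat solutions and zero for bubbles.

By \cite[Theorems 1 and 2]{vdB}, restated in \cite[Section 2]{FK}, two bounded solutions $v,w$ of \eqref{ode} coincide if $v(0)=w(0)$, $v'(0),w'(0)\ge0$ and $\cP(v)=\cP(w)$. Each $v_a$ takes the value $a_0$, as one sees by integrating \eqref{ode} over a period. So does the radial bubble. Therefore
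\begin{equation}\label{inj}
\text{the map $a\mapsto\cP(v_a)$ is injective and never zero on $(0,a_0]$.}
\end{equation}

\section{Linear analysis}\label{s3}

\subsection{Jacobi fields}
Statements of the following type are in \cite{AO,Ra,Ko}. We include a short proof of the one we need.

\begin{lemma}\label{jacobi}
Let $\Delta^2_{\rm cyl}\phi=pv_a^{p-1}\phi$ on $\R\times\Sp^{n-1}$, with $|\phi|\le C(1+|t|)$. If $a<a_0$ and the first variation of $\cP$ at $v_a$ in the direction $\phi$ vanishes, then $\phi\in\R v_a'$. If $a=a_0$ and the second variation vanishes, then $\phi=0$.
\end{lemma}

\begin{proof}
Let $k_l$ be the decaying fundamental solution of $\Delta^2_{\rm cyl}$ in degree $l$. It is the convolution of the functions $e^{-m|t|}/(2m)$ with $m=l+\gamma$ and $m=l+\gamma+2$. Hence $0<k_l\le k_1$ for $l\ge1$, and $|k_0'|<\gamma k_0$. As $v_a=k_0*v_a^p$, we get $|v_a'|<\gamma v_a$, and so
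\[
\Phi:=e^t(\gamma v_a+v_a')+e^{-t}(\gamma v_a-v_a')\asymp\cosh t.
\]
Both terms solve the linearized equation in degree one, by translation invariance in $x$ and the symmetry $t\mapsto-t$. Thus $\Phi=k_1*(pv_a^{p-1}\Phi)$. A component $\phi_l$ of degree $l\ge1$ satisfies $|\phi_l|\le k_1*(pv_a^{p-1}|\phi_l|)$. Since $|\phi_l|/\Phi\to0$ at infinity, evaluating at a maximum point of this quotient gives $\phi_l=0$. So $\phi=\phi(t)$.

If $a=a_0$, then $\phi=A\cos(\omega t+s)$. Every term of the second variation is nonnegative and their sum is positive unless $A=0$.

Let $a<a_0$. With $\psi=\phi''-\gamma^2\phi$, the radial equation reads $\phi''=\gamma^2\phi+\psi$, $\psi''=(\gamma+2)^2\psi+pv_a^{p-1}\phi$. Positive initial data produce exponential growth. The monodromy map is symplectic and fixes $v_a'$, so its eigenvalues are $1,1,\varrho,\varrho^{-1}$ with $|\varrho|>1$. Our $\phi$ lies in the generalized eigenspace of $1$, which is a symplectic plane. The first variation of the Hamiltonian $\cP$ is the symplectic pairing with $v_a'$. Its kernel in that plane is $\R v_a'$.
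\end{proof}

\subsection{The action of the metric on a bubble}
Let $[h]_\kappa<\infty$ with $0<\kappa<\gamma$. Define
\[
\psi_h=-S(P_h'U),\qquad N_h=\tfrac12p(p-1)U^{p-2}\psi_h^2,
\]
so that $\|\psi_h\|_{4,n-4-\kappa}\le C[h]_\kappa$, and
\[
\cF_j(h)=\int Z_j\,(P_h''U+P_h'\psi_h-N_h),\qquad 0\le j\le n.
\]
These are quadratic forms, bounded with respect to $[\,\cdot\,]_\kappa$.

By stereographic projection, $h$ is also an $H^2$ field of endomorphisms on the round sphere $(\Sp^n,\bar g)$. Let $h^{TT}$ be its transverse traceless (TT) part, $W'(h)$ the linearized Weyl tensor, and $\Lambda=\nabla^*\nabla+2$. Set
\[
\cY(h)=\langle h^{TT},\Lambda h^{TT}\rangle,\qquad
\cW(h)=\langle h^{TT},\Lambda(\Lambda+n-2)h^{TT}\rangle=\tfrac{n-2}{n-3}\|W'(h)\|^2_{L^2(\Sp^n)}.
\]
The last equality follows from two integrations by parts and the Bianchi identity. Finally, let
\[
\cQ=\cW+(n-4)\vartheta\,\cY,\qquad\vartheta=\frac{(n-2)(n^2+2n-4)}{8(n-1)}.
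\]
Since $0\le\cY\le\cW$, the form $\cQ$ depends only on $W'(h)$.

\begin{lemma}\label{second}
We have $\int Z_jP'_hU=0$, and hence $L\psi_h=-P_h'U$. There is $C_n>0$ such that, for trace-free polynomials $H$ of degree less than $\gamma$,
\[
\cF_0(H)=-2C_n\cQ(H,y\cdot\nabla H),\qquad\cF_j(H)=-2C_n\cQ(H,\partial_jH)\quad(j\ge1).
\]
\end{lemma}

\begin{proof}
By cutting off, it suffices to prove the identities for $h\in C_c^\infty$. The energy $J(h,u)=\int(\frac12uP_hu-\frac1{p+1}u^{p+1})$ is a positive multiple of
\[
\mathcal E(\tilde g)=\frac\gamma2\int_{\Sp^n}Q_{\tilde g}\,dv_{\tilde g}-\frac{c(n)}{p+1}\operatorname{vol}(\tilde g),\qquad\tilde g=(u/U)^{2/\gamma}\bar ge^h.
\]
The gradient of $\mathcal E$ at $\bar g$ is $O(n+1)$-invariant and vanishes in conformal directions, so it is zero. The same holds at every bubble, that is, $\int U_{\xi,\lambda}P_h'U_{\xi,\lambda}=0$. Differentiating in $(\xi,\lambda)$ gives the first assertion.

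The coefficient of $t^2$ in $J(th,U_{\xi,\lambda}+t\psi)$ is
\[
\frac12\int U_{\xi,\lambda}P''_hU_{\xi,\lambda}+\int\psi P_h'U_{\xi,\lambda}+\frac12\int\psi\,(\Delta^2-pU_{\xi,\lambda}^{p-1})\psi.
\]
Let $F_h(\xi,\lambda)$ be its critical value in $\psi$. By stationarity in $\psi$, the derivatives of $F_h$ at $(0,1)$ are the $\cF_j(h)$. Moreover, $F_h(\xi,\lambda)=F_{h(\xi+\lambda\,\cdot)}(0,1)$. So it remains to show that $F_h(0,1)=-C_n\cQ(h)$.

The Hessian of $\mathcal E$ vanishes on Lie derivatives of $\bar g$, and TT tensors are orthogonal for it to conformal directions. Hence $F_h(0,1)$ is a positive multiple of the Hessian at $h^{TT}$. For TT tensors $h$, the metrics $\bar ge^{th}$ have a fixed volume form, $R=n(n-1)+O(t^2)$ and $\Ric^\circ=\frac t2\Lambda h+O(t^2)$. The $t^2$-coefficient of $\int R$ is $-\frac14\cY(h)$, see \cite[4.60]{Be}. So that of $\int Q$ is
\[
-\frac{n^2-4}{16(n-1)}\cY(h)-\frac{\|\Lambda h\|^2}{2(n-2)^2}=-\frac{\cQ(h)}{2(n-2)^2}.\qedhere
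\]
\end{proof}

\subsection{The sign of the quadratic form}
Let $\cV_m$ be the space of trace-free symmetric matrix polynomials $H$ with $H(y)y=0$ whose terms have degrees between $2$ and $m$. We fix a norm $|\cdot|$ on it and put $D=\lfloor\gamma/2\rfloor$.

\begin{proposition}\label{sign}
{\rm(i)} If $n\le29$, then $-\cF_0$ is positive definite on $\cV_D$. If $n\ge30$, it is positive definite on $\cV_3$.

\noindent{\rm(ii)} If $n\ge30$, the map $\cF=(\cF_0,\dots,\cF_n):\cV_6\to\R^{n+1}$ has a zero at which its differential is onto.
\end{proposition}

\begin{proof}
Put $r=|y|=e^\tau$ and $\sh=\operatorname{sech}\tau$, so that $\bar g=\sh^2(d\tau^2+d\theta^2)$. The beta integrals $I_m(\sigma)=\int_\R\sh^me^{\sigma\tau}d\tau$ satisfy
\begin{equation}\label{beta}
\frac{I_m(\sigma+2)}{I_m(\sigma)}=\frac{m+\sigma}{m-\sigma-2},\quad
\frac{I_{m+2}(\sigma)}{I_m(\sigma)}=\frac{m^2-\sigma^2}{m(m+1)},\quad
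\int\sh^me^{\sigma\tau}\tanh\tau=\frac\sigma mI_m(\sigma).
\end{equation}

\step{Step 1: Separation of variables.}
A homogeneous element of $\cV_m$ is $r^dT$, where $T$ is a trace-free symmetric tensor on $\Sp^{n-1}$. Such tensors split into pairwise inequivalent, absolutely irreducible $O(n)$-modules of three types, each indexed by $l\ge2$ (see \cite{RO}). On each module, the linearization of $\Ric^\circ$ on $\Sp^{n-1}$ is $T\mapsto\frac\mu2T$:
\[
\begin{array}{llll}
\text{tensor type:}&T\text{ is TT},&\mu=l(l+n-2),&d=l,l+2,\dots\\
\text{vector type:}&T=\mathcal L_Xd\theta^2,\ \dive X=0,&\mu=0,&d=l+1,l+3,\dots\\
\text{scalar type:}&T=(\nabla^2Y_l)^\circ,&\mu=-\frac{n-3}{n-1}l(l+n-2),&d=l+2,l+4,\dots
\end{array}
\]
The last column contains all possible degrees. Indeed, in the three cases the Cartesian components of $T$, $\dive T$, $\dive\dive T$, respectively, are spherical harmonics of degree $l$, not all zero, while $r^dT$ is a polynomial.

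Normalize $\|T\|_{L^2}=1$ and write $\cQ_{de}=\cQ(r^dT,r^eT)$, and likewise $\cW_{de},\cY_{de}$. By Schur's lemma and Lemma~\ref{second}, $-\cF_0/C_n$ is a direct sum of the blocks
\[
B_{de}=\sigma\,\cQ_{de},\qquad\sigma=d+e.
\]

By conformal invariance of the Weyl tensor, $\cW_{de}=I_{n-4}(\sigma)w_{de}$, where $(w_{de})$ is a Gram matrix. Its diagonal is positive, because on the cylinder the component $W'(\partial_\tau,\cdot,\partial_\tau,\cdot)$ for $e^{d\tau}T$ is
\[
-\frac{(n-3)d^2+\mu}{2(n-2)}\,e^{d\tau}T\ne0.
\]
Next apply the argument of Lemma~\ref{second} to the Einstein--Hilbert functional. It shows that $-\frac14\cY$ is the critical value, over conformal factors, of the second order term. For $g_\tau=d\theta^2e^{f(\tau)T}$, the metric $d\tau^2+g_\tau$ has scalar curvature $R_{g_\tau}-\frac14f'^2|T|^2$. This gives
\begin{equation}\label{Y}
\cY(fT)=\int\sh^{n-2}(f'^2+\mu f^2)\,d\tau+\frac{n-2}{n-1}\big\langle\dot R,(-\Delta_{\Sp^n}-n)^{-1}\dot R\big\rangle,
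\end{equation}
where $\dot R=\sh^{-2}f\dive\dive T$. The last term is present only for the scalar type.

\step{Step 2: Blocks of size one.}
Here $B_{dd}\ge2d\,\cW_{dd}>0$. This proves the assertion on $\cV_3$. In Steps 3 and 4 we assume $n\le29$, so that $D\le6$.

\step{Step 3: Blocks of size two.}
The degrees are $d,d+2$ with $d\ge2$. For $m\in\{n-4,n-2\}$, \eqref{beta} gives
\[
\frac{I_m(2d)I_m(2d+4)}{I_m(2d+2)^2}=\frac{m^2-(2d+2)^2}{(m-2)^2-(2d+2)^2}>\Big(\frac{27}{25}\Big)^2>\frac98\ge\frac{(d+1)^2}{d(d+2)}.
\]
So the matrix $(\sigma I_m(\sigma))$ is positive definite. So is its entrywise product with any Gram matrix with positive diagonal. This applies to $(\sigma\cW_{de})$. It also applies to $(\sigma\cY_{de})$ for the tensor and vector types, where $\cY_{de}=(de+\mu)I_{n-2}(\sigma)$ with $\mu\ge0$.

There remains $(\sigma\cY_{de})$ for the scalar type with $l=2$ and degrees $4,6$. Here $\|\dive\dive T\|^2=2n(n+1)\frac{n-2}{n-1}$. The equation $(-\Delta_{\Sp^n}-n)\phi=\sh^{-2}e^{d\tau}Y_2$ is solved by
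\[
\phi=\sum_{j=2,4,\dots,d}x_je^{j\tau}(j-\tanh\tau)\,Y_2,
\]
where $x_{d+2}=0$ and $(j-1)(j+2)(n-j)x_j-j(j+3)(n+j+2)x_{j+2}=\delta_{j,d}+\delta_{j,d-2}$. With $I=I_{n-2}$, formula \eqref{Y} becomes
\[
\cY_{de}=(de+\mu)I(\sigma)+\frac{2n(n+1)(n-2)}{(n-1)^2}\sum_jx_j\big((n-3)j-e\big)I(j+e).
\]
Up to the common factor $\frac{4(n-3)}{3(n-1)^2(n-4)}$, the entries $\cY_{44},\cY_{46},\cY_{66}$ are therefore
\[
\frac{(7n-8)^2}{n+4}I(8),\qquad\frac{(7n-8)(17n-18)}{n+6}I(10),\qquad\frac{(17n-18)^2(n^2-n-32)}{(n^2-36)(n+8)}I(12).
\]
This block occurs only for $n=28,29$, and it is positive definite because
\[
\frac{\cY_{44}\cY_{66}}{\cY_{46}^2}=\frac{(n^2-n-32)(n-12)}{(n+4)(n-6)(n-14)}>\frac{n-12}{n-14}>\frac{25}{24}.
\]

\step{Step 4: The block of size three.}
It has tensor type, $l=2$ and degrees $2,4,6$, and it occurs only for $n=28,29$. Now $fT$ is TT on $\Sp^n$, and \eqref{Y} gives $\Lambda(fT)=\sh^{-2}(-f''+(n-2)f'\tanh\tau+2nf)T$. By \eqref{beta}, for every $n>16$,
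\begin{multline}\label{Qde}
\frac{(n-3)\,\cQ_{de}}{I_{n-4}(\sigma)}=(n-3)\big[(2n-d^2)(2n-e^2)+2(n-2)de\big]\\
+2n(n-2)(n-4+\sigma^2)+\vartheta\big((n-4)^2-\sigma^2\big)(de+2n).
\end{multline}
Normalize $B_{22}=1$. The other entries are then rational numbers given by \eqref{beta} and \eqref{Qde}. Rounded to five decimals, they are
\[
\begin{array}{c|ccccc}
n&B_{24}&B_{26}&B_{44}&B_{46}&B_{66}\\\hline
28&2.40995&6.10082&6.47500&19.28386&69.39073\\
29&2.36571&5.83650&6.18307&17.77076&61.02097
\end{array}
\]
The second and third pivots of Gaussian elimination are $0.67,\ 0.71$ for $n=28$ and $0.59,\ 0.17$ for $n=29$, each with error less than $0.01$. This proves (i).

\step{Step 5: The same block is indefinite for $n\ge30$.}
Take $(x_2,x_4,x_6)=(30,-20,3)$ and $m=n-30$. From \eqref{beta} and \eqref{Qde},
\[
\sum x_dx_eB_{de}=\frac{8n(n+2)I_{n-4}(4)}{(n-3)(n-10)(n-12)(n-14)(n-16)}\big[3X-\vartheta(n-16)Y\big],
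\]
where
\begin{align*}
X&=64484352-5688256m-121056m^2-43516m^3-2136m^4-13m^5,\\
Y&=361728+408752m+25244m^2+1948m^3+13m^4.
\end{align*}
For $m\ge0$ we have $\vartheta>115$, so $3X<2\cdot10^8<\vartheta(n-16)Y$. The sum is negative, while $B_{22}>0$.

\step{Step 6: Proof of (ii).}
Let $E_l$ be the module of tensor type, which has highest weight $(l,2,0,\dots)$. Take $H=fT$ with $0\ne T\in E_2$ and $f\in\operatorname{span}\{r^2,r^4,r^6\}$. Such $H$ are even in $y$, so $\cF_j(H)=0$ for $j\ge1$.

For $\xi\in\R^n$ and $K=r^3T'$ with $T'\in E_3$, Lemma~\ref{second} gives
\[
\sum_{j\ge1}\xi_j\,d\cF_j(H)K=-2C_n\big[\cQ(\partial_\xi H,K)+\cQ(H,\partial_\xi K)\big].
\]
This is an invariant trilinear form in $(\xi,T,T')$. The module $E_3$ is the Cartan component of $\R^n\otimes E_2$ and occurs there once. Hence the form equals $\ell(f)\langle\pi(\xi\otimes T),T'\rangle$, where $\pi$ is the Cartan projection and $\ell$ is linear.

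We claim that $\ell(r^2)\ne0$. For $H=r^2T$, the field $\partial_\xi H$ is linear, so $W'(\partial_\xi H)=0$. Choose $K$ and $\xi$ such that the constant tensor $W'(\partial_\xi K)=\partial_\xi W'(K)$ is nonzero. Every algebraic Weyl tensor is $W'(r^2T)$ for some $T\in E_2$. For the corresponding $T$, the bracket equals $\cQ(H)>0$, and the claim follows.

By Step 5, the null vectors of $B$ outside its kernel span $\R^3$. Choose one, $f$, with $\ell(f)\ne0$. Then $\cF(fT)=0$, and varying $f$ shows that the image of $d\cF$ contains the $0$-th coordinate axis. The Cartan product of nonzero vectors is nonzero \cite{Ea}; by the Borel--Weil theorem it is a product of nonzero holomorphic sections. So no $\xi\ne0$ annihilates the image of $(d\cF_j)_{j\ge1}$, and $d\cF$ is onto.
\end{proof}

\section{A priori estimates}\label{s4}

We first normalize the problem. Take normal coordinates at the origin and divide $g$ by $(\det g)^{1/n}=1+O(|x|^2)$. Then dilate and cut off. By conformal covariance, we may assume that $g=e^h$ on $\R^n$, where $h$ is supported in $B_2$, $h=O(|x|^2)$ and $\|h\|_{C^{n+5}}\le\eta$. The small constant $\eta$ will depend only on $n$.

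\subsection{Integral representation}
The next lemma adapts the representation used in \cite{JX}.

\begin{lemma}\label{rep}
Let $u$ be a positive solution to \eqref{eq}. If $u$ is complete, it satisfies \eqref{pos}. If it satisfies \eqref{pos}, there is $\rho>0$ such that $u^p\in L^1(B_\rho)$ and
\begin{equation}\label{repr}
u=\hat u+b\quad\text{in }B_\rho,\qquad\hat u=G(1_{B_\rho}u^p),
\end{equation}
where $b$ is smooth and bounded in $B_\rho$, and $b(0)>0$.
\end{lemma}

\begin{proof}
Let $\phi=\chi(4x)(1-\chi(x/\eps))$ and $m=4p/(p-1)$. Then $|P_g\phi^m|\le C(1+\eps^{-4}1_{B_{2\eps}})\phi^{m/p}$, and $\eps^{-4}1_{B_{2\eps}}\to0$ in $L^{p/(p-1)}$. Testing \eqref{eq} with $\phi^m$ and using H\"older's inequality, we get $u\in L^p(B_{1/4})$. The same cut-off shows that \eqref{eq} holds across the origin in the sense of distributions. So for $\rho\le1/4$, the function $b_\rho=u-G(1_{B_\rho}u^p)$ solves $P_gb_\rho=0$ in $B_\rho$, and it is smooth and bounded there.

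The number $\ell=b_\rho(0)+\int_{B_\rho}G(0,y)u^p\,dy\in(-\infty,\infty]$ does not depend on $\rho$, and $b_\rho(0)\to\ell$ as $\rho\to0$. By Fatou's lemma, $\liminf_{x\to0}u\ge\ell$. Suppose $\ell<\infty$. For $s=\max\{1,1/\gamma\}$, the function $|x|^{(4-n)s}$ is superharmonic, so $\|G(r\,\cdot,y)\|_{L^s(\Sp^{n-1})}\le C|y|^{4-n}$. By dominated convergence the spherical means of $u$ tend to $\ell$, so $\liminf u=\ell$. By Minkowski's inequality the spherical means of $u^{1/\gamma}$ are bounded. Hence some ray has finite length, and $u$ is not complete. Both assertions follow.
\end{proof}

By \eqref{repr} and Fatou's lemma, every blow-up limit $u_\infty$ of $u$ at the origin satisfies $u_\infty\ge\frac12\Gamma*u_\infty^p$. It is thus positive or identically zero.

\subsection{A balance inequality and the upper bound}
From now until the end of Section~\ref{s5}, the hypotheses of Theorem~\ref{main} are in force. The next result says that a bubble can form only if it contains further concentration.

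\begin{proposition}\label{balance}
Let $\xi_k\to0$ and $\lambda_k\to0$, and suppose that $u_k=\lambda_k^\gamma u(\xi_k+\lambda_k\,\cdot)\to U$ in $L^1_{\rm loc}(\R^n)$. Let $K\ge2U(0)$ and $A_k=\{y:u_k(y)>4U(y),\ |\xi_k+\lambda_ky|<\rho\}$. Then, with $C$ independent of $k$, for large $k$,
\begin{equation}\label{bal}
\lambda_k^\gamma+\int_{A_k}Uu_k^p\le C\int_{B_3\cap\{u_k>K\}}u_k^p.
\end{equation}
\end{proposition}

\begin{proof}
In this proof, constants called $C$ depend only on $n$.

\step{Step 1: Choice of coordinates.}
For $\xi$ near $0$, take conformal normal coordinates at $\xi$ \cite[Theorem 5.1]{LP}, based on the frame $g(\xi)^{-1/2}$. Replace the coordinate map by its Taylor polynomial $\xi+x+q_\xi(x)$ of degree $D+1$. The coefficients of $q_\xi$ are $O(\eta)$ and continuous in $\xi$. So $\Phi_\xi(x)=\xi+x+\chi(x)q_\xi(x)$ is a diffeomorphism of $\R^n$, and $d\Phi_\xi(0)\to\mathrm{Id}$ as $\xi\to0$.

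Write $\Phi_\xi^*g=\omega_\xi^{2/\gamma}e^{h_\xi}$ with $h_\xi$ trace-free. Then $\omega_\xi=1+O(\eta)$, $\omega_\xi(0)=1$, $h_\xi$ is supported in $B_3$, and $\|h_\xi\|_{C^{D+5}}\le C\eta$. The Taylor polynomial $H_\xi$ of degree $D$ of $h_\xi$ lies in $\cV_D$. Put
\[
v_{\xi,\lambda}(y)=\lambda^\gamma(\omega_\xi\,u\circ\Phi_\xi)(\lambda y).
\]
Near $(z,\mu)=(0,1)$, the map $(z,\mu)\mapsto\big(\int\zeta_j(v_{\xi_k+\lambda_kz,\lambda_k\mu}-U)\big)_j$ converges uniformly to the map $\big(\int\zeta_j(\mu^\gamma U(z+\mu\,\cdot)-U)\big)_j$. The latter has a nondegenerate zero at $(0,1)$. By degree theory there are $\xi=\xi_k+o(\lambda_k)$ and $\lambda=(1+o(1))\lambda_k$ such that $v=v_{\xi,\lambda}$ satisfies
\[
\int\zeta_j(v-U)=0\quad(0\le j\le n),\qquad v\to U\quad\text{in }L^1_{\rm loc}.
\]
From now on we omit the index $k$.

Let $\hat v,\tilde b,\Omega,\tilde G$ be the transforms of $\hat u,b,B_\rho,G$ under the same change of variables. Put $\tilde h=h_\xi(\lambda\,\cdot)$ and $P=P_{\tilde h}$. Then $v=\hat v+\tilde b$ in $\Omega$ and $\hat v=\tilde G(1_\Omega v^p)$. The kernel $\tilde G$ inverts $P$ and, for large $k$, satisfies the hypotheses of Lemma~\ref{linear}(ii).

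Let $\kappa=\frac\gamma2+\frac18$, so that $D<\kappa<\min\{D+1,\gamma\}$. Define
\begin{gather*}
\eps=|H_\xi(\lambda\,\cdot)|+\lambda^\kappa,\qquad\nu=\lambda^\gamma b(0),\\
N=v^p-U^p-V(v-U)\ge0,\qquad M=\int_\Omega UN+\nu+\eps^2.
\end{gather*}
We have $N\ge C^{-1}v^p$ where $v>2U$. Our change of variables alters $u_k$, $\jy$ and the volume element by factors $1+O(\eta)+o(1)$. So \eqref{bal} follows if $M$ is bounded by a constant times $\int_{A'}v^p$, where $A'=B_2\cap\{v>2K\}$. Assume to the contrary that, along a subsequence,
\begin{equation}\label{contra}
\int_{A'}v^p=o(M).
\end{equation}

\step{Step 2: The error equation.}
By Taylor's theorem, $[\tilde h]_\kappa\le C\eps$, $[\tilde h]_1\le C\eta\lambda$ and $[\tilde h]_0\le C\eta$. Along a subsequence, $\tilde h/\eps\to H\in\cV_D$ in $C^4_{\rm loc}$, with $|H|\le1$. If $n\ge30$, the Weyl hypothesis gives $\lambda^3=O(\eps)$, and hence $H\in\cV_3$. In all cases, Proposition~\ref{sign}(i) and $\lambda^{2\kappa}=o(\nu)$ yield
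\begin{equation}\label{coer}
-\cF_0(H)\ge C^{-1}|H|^2,\qquad\eps^2\le2\eps^2|H|^2+o(M).
\end{equation}
Let $\psi=\psi_{\tilde h/\eps}$ and $E=(P-\Delta^2-P'_{\tilde h})U+\eps(P-\Delta^2)\psi$. By Lemma~\ref{second},
\[
P(U+\eps\psi)=U^p+\eps V\psi+E.
\]
By \eqref{pert}, $\|E\|_{0,n-2\kappa}\le C\eps^2$. Also $[\tilde h/\eps-H]_{\kappa'}\to0$ for $\kappa<\kappa'<\gamma$, so $\psi\to\psi_H$ in $W^{4,2n}_{\rm loc}$. Since $2\kappa<n-4$, it follows that
\begin{equation}\label{E}
\int U|E|\le C\eps^2,\qquad\int Z_0E=\eps^2\Big(\cF_0(H)+\int Z_0N_H+o(1)\Big).
\end{equation}
The function $w=\hat v-U-\eps\psi$ satisfies $w=\tilde G(Vw+f)$, where
\[
f=1_\Omega(N+V\tilde b)-E-1_{\R^n\setminus\Omega}\big(U^p+V(\hat v-U)\big).
\]
Outside $\Omega$ we have $|y|\ge\rho/(2\lambda)$ and $\hat v+U=O(\nu)$. So the last term is $o(\nu)$ in $L^1(U\,dy)$. Moreover, $\tilde b/\nu$ is bounded on $\Omega$ and tends to $1$ locally uniformly. Thus $\int U|f|\le CM$ for large $k$.

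Put $m_j=\int\zeta_jw=-\int\zeta_j\tilde b$, so that $|m_j|\le C\nu$. Since $LZ_j=0$, we have
\begin{equation}\label{PZ}
|(P-V)Z_j|\le C\eta\lambda\jy^{1-n}1_{B_{3/\lambda}}.
\end{equation}
Applying Lemma~\ref{linear}(ii) to $w-\sum m_jZ_j$, we obtain
\begin{equation}\label{w}
\|w\|_*\le CM.
\end{equation}

\step{Step 3: Testing with $Z_0$.}
By the symmetry of $\tilde G$ and Fubini's theorem, $\int Z_0f=\int w\,(P-V)Z_0$. Summing \eqref{PZ} over dyadic annuli bounds this by $C\eta\|w\|_*$. With \eqref{Z0}, \eqref{E} and \eqref{w}, we get
\begin{equation}\label{test}
\int_\Omega Z_0N+\gamma\nu\int U^p-\eps^2\Big(\cF_0(H)+\int Z_0N_H\Big)\le(C\eta+o(1))M.
\end{equation}

\step{Step 4: The nonlinear term.}
By \eqref{coer}, we can fix $R=R(n)\ge2$ with $\int_{|y|>R}Z_0N_H\le-\frac12\cF_0(H)$. Split $\Omega$ into $A=B_R\cap\{v\le2K\}$, the set $A'$, and the rest $A''$.

On $A$, the derivative of $a\mapsto a^p-U^p-V(a-U)$ between $v$ and $U+\eps\psi$ is bounded, and it tends to zero in measure. By \eqref{w}, $v-U-\eps\psi=w+\tilde b$ is $O(M)$ in $L^q(B_R)$. H\"older's inequality and Taylor's theorem give
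\[
\int_A|N-\eps^2N_H|=o(M).
\]
Also $|B_R\setminus A|\to0$. On $A'$, \eqref{contra} gives $\int_{A'}N=o(M)$. On $A''$ we have $|y|\ge2$, so $Z_0\ge\frac\gamma2U$. Therefore \eqref{test} implies
\[
\frac\gamma2\int_{A''}UN+\gamma\nu\int U^p-\frac{\eps^2}2\cF_0(H)\le(C\eta+o(1))M.
\]
The same splitting gives $M\le\int_{A''}UN+\nu+C\eps^2+o(M)$. With \eqref{coer} we conclude that $M\le(C\eta+o(1))M$. This is a contradiction once $\eta=\eta(n)$ is small.
\end{proof}

\begin{proof}[Proof of the upper bound in Proposition~\ref{estimates}]
Suppose that $|x_k|^\gamma u(x_k)\to\infty$ with $x_k\to0$. Rescale $u$ to height one at a maximum point of $(|x_k|/2-|x-x_k|)^\gamma u(x)$ in $B_{|x_k|/2}(x_k)$. The rescaled functions are bounded by $2^\gamma$ on balls exhausting $\R^n$. A subsequence converges locally uniformly to a positive entire solution, which is a bubble by Theorem~\ref{thmA}. Adjusting centers and scales, we may assume that it is $U$. Then the right-hand side of \eqref{bal} vanishes for large $k$, which is impossible.
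\end{proof}

\subsection{Removable singularities}
Let $v=|x|^\gamma u$ in cylindrical coordinates. By the upper bound and elliptic estimates, $v$ is bounded in $C^{4,\alpha}$ for large $t$, and $\Delta^2_{\rm cyl}v=v^p+O(e^{-t})$. Hence
\begin{equation}\label{poh}
\cP(t,v)=\cP_\infty+O(e^{-t})
\end{equation}
for a number $\cP_\infty$, the {\it Pohozaev invariant} of $u$. Every sequence of translates $v(t_k+\cdot)$ with $t_k\to\infty$ subconverges in $C^4_{\rm loc}$. The limit is zero or one of the solutions in Theorem~\ref{thmA}, and its Pohozaev integral is $\cP_\infty$.

\begin{proof}[End of the proof of Proposition~\ref{estimates}]
Let $\cP_\infty=0$. By \eqref{inj}, every nonzero limit is a bubble. In cylindrical coordinates each bubble has supremum at least $1$. Those with supremum at most $C$ satisfy $|\xi|\le C'\lambda$. Modulo translations in $t$, they form a compact family that decays uniformly at both ends.

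Let $m(t)=\max_\theta v(t,\theta)$ and $t_0=-\ln\rho$. It follows that, for large $t$, the set $\{m\ge1/2\}$ consists of clusters of bounded diameter whose gaps tend to infinity. Pick one point $t_k$ in each cluster, with $t_0<t_1<t_2<\cdots$. Then $m(t)\to0$ as $\operatorname{dist}(t,\{t_k\}_{k\ge0})\to\infty$.

\step{Claim 1:} $m(t)\le Cf(t)\le C\sum_{k\ge0}e^{-\gamma|t-t_k|}$ for $t>t_0$, where
\[
f(t)=e^{-\gamma t}+\int_{t_0}^\infty e^{-\gamma|t-s|}m(s)^p\,ds.
\]
The first inequality follows from \eqref{repr}, since the mean of $|x-y|^{4-n}$ over $\{|y|=r\}$ is at most $\max\{|x|,r\}^{4-n}$. The function $f$ is bounded, and $-f''+\gamma^2f=2\gamma m^p\le Cm^{p-1}f$. Fix $\gamma'\in(\gamma/p,\gamma)$. Outside a fixed neighborhood of $\{t_k\}$ we have $f''\ge\gamma'^2f$. By comparison, $f\le C\sum e^{-\gamma'|t-t_k|}$. Inserting this in the definition of $f$ proves the claim, because $p\gamma'>\gamma$.

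\medskip
If there are finitely many $t_k$, Claim 1 says that $u$ is bounded. By \eqref{repr} and elliptic regularity it is then smooth. Suppose there are infinitely many. Put $\ell_k=t_{k+1}-t_k\to\infty$ and $s_k=t_k+\ell_k/2$.

\step{Claim 2:} $\gamma\ell_k\ge t_k-C$.

We have $v\ge C^{-1}$ on the slabs $|t-t_k|\le1$. So \eqref{repr} gives $v\ge C^{-1}e^{-\gamma|t-t_k|}$ for large $t$ and $k$. With Claim 1,
\[
v\asymp e^{-\gamma\ell_k/2}\cosh\gamma(t-s_k)\quad\text{on }[t_k,t_{k+1}].
\]
Hence $e^{\gamma\ell_k/2}v(s_k+\cdot)$ subconverges in $C^3_{\rm loc}$ to a solution of $\Delta^2_{\rm cyl}\tilde v=0$ comparable to $\cosh\gamma t$. By separation of variables, $\tilde v=Ae^{\gamma t}+Be^{-\gamma t}$ with $A,B\asymp1$. Then
\[
e^{\gamma\ell_k}\cP(s_k,v)\to-8\gamma^2(\gamma+1)|\Sp^{n-1}|AB.
\]
Now \eqref{poh} gives $e^{-\gamma\ell_k}\le Ce^{-t_k}$.

\step{Claim 3:} $\ell_k\le\ell_{k-1}+C$.

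Choose $\lambda_k\asymp e^{-t_k}$ and $|\xi_k|\le C\lambda_k$ according to the bubble at $t_k$. By the upper bound, $u_k\to U$ in $L^1_{\rm loc}$, so Proposition~\ref{balance} applies. On the slab $|t-t_{k-1}|\le1$ we have $u_k\asymp e^{-\gamma\ell_{k-1}}$ and $U\asymp e^{-2\gamma\ell_{k-1}}$. So this slab lies in $A_k$ and contributes at least $C^{-1}e^{-\gamma\ell_{k-1}}$ to the left-hand side of \eqref{bal}. By Claim 1, $u_k\le K$ for $t\le s_k$ if $K$ is a large constant. The right-hand side of \eqref{bal} is then at most
\[
Ce^{\gamma t_k}\int_{s_k}^\infty e^{-\gamma t}m^p\,dt\le Ce^{\gamma(t_k-s_k)}f(s_k)\le Ce^{-\gamma\ell_k}.
\]

\medskip
Claims 3 and 2 give $\ell_k=O(k)$ and then $t_k=O(k)$. This contradicts $\ell_k\to\infty$.
\end{proof}

\section{Local asymptotic behavior}\label{s5}

We select the phase by a variant of the compactness argument of \cite{KMPS,Ma}.

\begin{proof}[Proof of Theorem~\ref{main}]
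Suppose the singularity is not removable. By Proposition~\ref{estimates}, $\cP_\infty\ne0$. By \eqref{inj}, all limits of translates of $v$ are translates of a single $v_a$. Thus
\[
d(t):=\min_s\|v-v_a(\cdot+s)\|_{L^2([t,t+2]\times\Sp^{n-1})}\to0\quad\text{as }t\to\infty.
\]
Let $s(t)$ be a minimizer, with $s(t)=0$ if $a=a_0$. If $a<a_0$, uniqueness for \eqref{ode} shows that $s\mapsto v_a(\cdot+s)$ embeds the circle of phases in $L^2([0,1])$. So, modulo the period,
\begin{equation}\label{phase}
|s(t+1)-s(t)|\le C(d(t)+d(t+1)).
\end{equation}

\step{Claim:} There is $L_0$ such that $d(t)\le\frac12\sup_{|t'-t|\le L_0}d(t')+e^{-t/4}$ for all large $t$.

Otherwise there are $t_k\ge k^2$ with $d(t_k)>\frac12\sup_{|t'-t_k|\le k}d(t')+e^{-t_k/4}$. Put
\[
\phi_k=\frac{v(t_k+\cdot)-v_a(t_k+s(t_k)+\cdot)}{d(t_k)}.
\]
By \eqref{phase}, the $L^2$ norm of $\phi_k$ on $[j,j+2]\times\Sp^{n-1}$ is at most $C(1+|j|)$ for $|j|\le k$. By elliptic estimates, $\phi_k$ subconverges in $C^3_{\rm loc}$ to a Jacobi field $\phi$ of at most linear growth along a translate $\bar v$ of $v_a$. On $[0,2]\times\Sp^{n-1}$ it has norm one and, by minimality, it is orthogonal to $\bar v'$.

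By \eqref{poh}, $\cP(t_k,v)-\cP(v_a)=o(d(t_k)^2)$. So the first variation of $\cP$ in the direction $\phi$ vanishes. If $a=a_0$, then $\bar v$ is a critical point of $\cP$, and the second variation vanishes as well. Lemma~\ref{jacobi} gives $\phi=0$, a contradiction. The claim is proved.

\medskip
Iterating the claim for $\sup_{t'\ge t}d(t')$, we get $d(t)\le Ce^{-\alpha t}$ for some $\alpha\in(0,1)$. By \eqref{phase}, $s(j)$ converges at this rate to a phase $T$ as the integer $j\to\infty$. Elliptic estimates then give $|v-v_a(\cdot+T)|\le Ce^{-\alpha t}$, which is \eqref{asym}.
\end{proof}

\section{Counterexamples in dimensions $n\ge30$}\label{s6}

\begin{proof}[Proof of Theorem~\ref{counter}]
Now $\gamma\ge13$ and $1<p<2$. By Proposition~\ref{sign}(ii), there is a smooth family $H_\tau\in\cV_6$, $\tau\in\R^{n+1}$, $|\tau|\le\tau_0$, such that $\cF(H_\tau)=\tau$.

\step{Step 1: The ansatz.}
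Let $\delta>0$ be small. For $k\ge1$ put $x_k=2^{-k}e_1$ and $r_k=2^{-k}/10$, and take any
\[
0<\lambda_k\le\delta2^{-k^2},\qquad\eps_k=\lambda_k^{\gamma/2-1/4}.
\]
Near $x_k$ we use the variables $z=(x-x_k)/r_k$ and $y=z/\lambda_k$. The balls $\{|z|<2\}$ are disjoint. Given $|\tau_k|\le\tau_0$, let
\[
g=e^h,\qquad h=\sum_kh_k,\qquad h_k=\eps_k\chi(z)H_{\tau_k}(y).
\]
Since $\eps_k\lambda_k^{-6}\le\lambda_k^{1/4}$, we have $|\nabla_x^jh_k|\le C_jr_k^{-j}\lambda_k^{1/4}$. So $g$ is smooth and Euclidean to infinite order at $0$. In the variable $y$,
\begin{equation}\label{hk}
[h_k]_0\le C\lambda_k^{1/4},\qquad[h_k]_6\le C\eps_k,\qquad[h_k]_3^2\le C\eps_k\lambda_k^{1/4}.
\end{equation}
With $u_0=a_0|x|^{-\gamma}$, we look for
\[
u=u_0+\phi+\sum_k\chi(z)(r_k\lambda_k)^{-\gamma}(U+\phi_k)(y),\qquad\phi_k=\eps_k(\psi_{H_{\tau_k}}+\omega_k).
\]
Let $\|\phi\|_{\rm cyl}=\sup_{t\ge0}e^{t/2}\||x|^\gamma\phi\|_{W^{4,2n}([t,t+1]\times\Sp^{n-1})}$. The unknowns $(\phi,(\omega_k),(\tau_k))$ range over the convex set $\mathcal K$ defined by
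\[
\|\phi\|_{\rm cyl}\le\delta^{1/8},\qquad\|\omega_k\|_{4,\gamma+1}\le\lambda_k^{1/8},\qquad|\tau_k|\le\tau_0.
\]
All estimates below are uniform in $k$ and on $\mathcal K$. We write $\lambda,\eps,H$ for $\lambda_k,\eps_k,H_{\tau_k}$.

On $\{|z|<2\}$, the rescaled background $b=(r_k\lambda)^\gamma(u_0+\phi)$ satisfies $b\asymp\lambda^\gamma$. By Young's inequality, $U+b\ge C^{-1}\lambda^{(\gamma-1)/2}\jy^{-\gamma-1}$. Hence
\begin{equation}\label{small}
|\phi_k|\le C\eps\jy^{-\gamma-1}\le C\lambda^{1/4}(U+b).
\end{equation}
In particular, $u\ge C^{-1}|x|^{-\gamma}$ and $u(x_k)\ge C^{-1}\lambda_k^{-\gamma}$.

\step{Step 2: The inner equations.}
Let $A_k=\{U\ge\lambda^{\gamma+1/4}\}\subset\{|z|<1\}$. We require, on all of $\R^n$ and in the variable $y$,
\begin{equation}\label{inner}
\begin{gathered}
P_{h_k}(U+\phi_k)=U^p+V\phi_k+N_k,\\
N_k=1_{A_k}\big[(U+\phi_k+b)^p-b^p-U^p-V\phi_k\big].
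\end{gathered}
\end{equation}
By Lemma~\ref{second}, this is $\eps L\omega_k=f_k$, where
\[
f_k=P'_{\eps H-h_k}U-(P_{h_k}-\Delta^2-P'_{h_k})U-(P_{h_k}-\Delta^2)\phi_k+N_k.
\]
We claim that, as $\delta\to0$,
\begin{equation}\label{fk}
\|f_k\|_{0,\gamma+5}\le C\eps\lambda^{1/4},\qquad\eps^{-2}\Big(\int Z_jf_k\Big)_{0\le j\le n}=-\tau_k+o(1).
\end{equation}

The first term of $f_k$ is $O(\eps\jy^{6-n})$ and is supported in $|y|\ge1/\lambda$. So it obeys the norm bound, and it is orthogonal to the $Z_j$ by Lemma~\ref{second}.

The next two terms obey the norm bound by \eqref{pert} and \eqref{hk}. Divided by $\eps^2$, they are bounded in $\|\cdot\|_{0,\gamma-1}$, and locally their sum is $-P_H''U-P_H'\psi_H+o(1)$. Since $U\jy^{1-\gamma}$ is integrable, we can pass to the limit in their integrals against $Z_j$.

On $A_k$ write $N_k=N'+N''$, where
\[
N'=(U+b+\phi_k)^p-(U+b)^p-p(U+b)^{p-1}\phi_k.
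\]
By \eqref{small} and $p<2$,
\[
|N'|\le C(U+b)^{p-2}\phi_k^2\le C\lambda^{1/4}\jy^{-4}|\phi_k|,\qquad U|N'|\le C\eps^2\jy^{-n-6}.
\]
Also $\eps^{-2}N'=N_H+o(1)$ locally. The remaining part satisfies
\[
|N''|\le Cb(U+b)^{p-1}\le C\lambda^\gamma(\jy^{-8}+\lambda^4).
\]
As $\jy\le C\lambda^{-1/2-1/(8\gamma)}$ on $A_k$, we get $\|1_{A_k}N''\|_{0,\gamma+5}\le C\lambda^{\gamma/2+1}$ and $\int_{A_k}U|N''|\le C\lambda^\gamma=C\eps^2\lambda^{1/2}$. Adding up and using $\cF(H)=\tau_k$, we obtain \eqref{fk}.

\step{Step 3: The outer equation.}
Given \eqref{inner}, equation \eqref{eq} is equivalent to
\begin{equation}\label{outer}
\begin{aligned}
(\Delta^2-pu_0^{p-1})\phi={}&(\Delta^2-P_h)(u_0+\phi)\\
&+\big[(u_0+\phi)^p-u_0^p-pu_0^{p-1}\phi\big]+\sum_kR_k.
\end{aligned}
\end{equation}
Here $R_k$ is supported in $\{|z|<2\}$ and, with $\chi=\chi(z)$ and operators acting in $y$,
\begin{multline*}
(r_k\lambda)^{\gamma+4}R_k=1_{\R^n\setminus A_k}\big[(b+\chi(U+\phi_k))^p-b^p-\chi(U^p+V\phi_k)\big]\\
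-[P_{h_k},\chi](U+\phi_k).
\end{multline*}
Outside $A_k$ we have $U+|\phi_k|\le C\lambda^{1/4}b$. The commutator is supported where $|y|\asymp1/\lambda$ and is $O(\lambda^{2\gamma+4}+\eps\lambda^{\gamma+5})$, while $b^p\asymp\lambda^{\gamma+4}$. Hence $|R_k|\le C\lambda_k^{1/4}u_0^p$. In cylindrical coordinates, the right-hand side of \eqref{outer} therefore has $L^{2n}$ norm at most $C\delta^{1/4}e^{-t/2}$ on $[t,t+1]\times\Sp^{n-1}$. We extend it by zero to $t<0$.

The operator on the left becomes $\Delta^2_{\rm cyl}-pK_0$. Its indicial roots $\varrho$ solve
\[
(\varrho^2-(l+\gamma)^2)(\varrho^2-(l+\gamma+2)^2)=pK_0,
\]
so $\varrho^2$ is real. For $\varrho^2=1/4$, the left side is less than $K_0$ if $l=0$. If $l\ge1$, it exceeds its value at $l=\varrho=1$, which is $pK_0$. Thus no root has real part $\pm1/2$. The operator is therefore an isomorphism on the whole cylinder between the spaces with weight $e^{t/2}$. Inverting it on the right-hand side of \eqref{outer} gives $\tilde\phi$ with $\|\tilde\phi\|_{\rm cyl}\le C\delta^{1/4}$.

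\step{Step 4: The fixed point.}
By Step 3, \eqref{fk} and Lemma~\ref{linear}(i), for small $\delta$ the map
\[
\phi\mapsto\tilde\phi,\qquad\omega_k\mapsto\eps_k^{-1}Sf_k,\qquad\tau_k\mapsto\tau_k+\eps_k^{-2}\Big(\int Z_jf_k\Big)_j
\]
sends $\mathcal K$ into itself. Give $\mathcal K$ the product topology, with weak $W^{4,2n}_{\rm loc}$ convergence for the functions. It is then compact and metrizable.

The map is continuous. Indeed, the right-hand sides are affine in the fourth derivatives, with coefficients continuous in the $\tau_k$. The lower derivatives converge locally uniformly, and the integrals have uniformly small tails. By uniqueness, the two linear solution operators preserve bounded weak convergence.

The Schauder--Tychonoff theorem gives a fixed point. There $\int Z_jf_k=0$ for all $j,k$, so \eqref{inner} and \eqref{outer} hold. Thus $u$ is a positive solution to \eqref{eq}, smooth by elliptic regularity. It is complete because $u\ge C^{-1}|x|^{-\gamma}$. Finally, the $\lambda_k$ can be taken so small that $\lambda_k^{-\gamma}\ge k\varphi(2^{-k})$.
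\end{proof}

\section{Final considerations}

\noindent{\bf Coupled systems.} Multiplying the solution of Theorem~\ref{counter} by a constant unit vector with positive entries gives a counterexample for the system $P_gu_i=|\mathcal U|^{p-1}u_i$ in each dimension $n\ge30$. We have not proved the analogue of Theorem~\ref{main} for this system, nor for the matrix potentials proposed in \cite{AO}.

\medskip
\noindent{\bf Higher orders.} K\"onig \cite{Ko} has classified the flat singular solutions for all powers of the Laplacian. We expect the critical dimension for the corresponding GJMS equations to be governed by the analogue of Proposition~\ref{sign}. We do not determine it here.

\end{document}
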